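\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\Nm}{\mathcal{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sumstar}{\sideset{}{^*}\sum}
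\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator*{\res}{res}

\begin{document}

\title[Twisted $L$-functions over number fields]{The second moment of twisted $\GL(2)$ $L$-functions over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi_1,\pi_2$ be cuspidal automorphic representations of $\GL(2)$ over an arbitrary number field. We evaluate, with a power saving, the average of
$L(1/2,\pi_1\otimes\chi)\overline{L(1/2,\pi_2\otimes\chi)}$
over the primitive Hecke characters of a single large conductor $\fq$ coprime to the levels. The factorization of $\fq$ is arbitrary, there is no integration along the critical line, and the Ramanujan conjecture is not assumed. We deduce positive proportion and simultaneous non-vanishing for every such admissible conductor. The main new input is a bound for bilinear forms in Kloosterman sums over rings of integers that improves on Plancherel's identity for all lengths up to $(\Nm\fq)^{1-\eta}$.
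\end{abstract}

\maketitle

\section{Introduction}

\subsection{The main result}

A moment of $L$-functions becomes harder as the conductor of the summand grows relative to the size of the family. Power savings are rare once the former reaches the fourth power of the latter. Two basic examples at this threshold are
\begin{equation}\label{AB}
\sumstar_{\chi\bmod q}|L(1/2,\chi)|^4\qquad\text{and}\qquad \sumstar_{\chi\bmod q}|L(1/2,f\otimes\chi)|^2,
\end{equation}
where $f$ is a fixed cusp form. The first was evaluated with a power saving by Young \cite{Yo} for prime $q$ and by Wu \cite{Wu} in general. For the second, Blomer and Mili\'cevi\'c \cite{BM} treated moduli with a suitable factorization. Prime moduli followed from \cite{BFKMM} and the work of Kowalski, Michel and Sawin \cite{KMS}. The remaining moduli were settled by Mili\'cevi\'c, Qin and Wu \cite{MQW} and by Pascadi \cite{Pa}, and Blomer and Pascadi \cite{BP} improved the saving to $q^{-1/90+\eps}$.

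These results concern the field $\Q$. Over other number fields, second moments that include an integral along the critical line were evaluated by Diaconu and Garrett \cite{DG}. We are not aware of a published power saving at the central point for the second sum in \eqref{AB} over any field other than $\Q$, even for prime moduli. In this paper we obtain one for all number fields, all cusp forms and all moduli coprime to the level.

\bigskip

Let $F$ be a number field of degree $d$, with ring of integers $\OO$ and different $\fD$. We write $\Nm$ for the absolute norm of an ideal or of an element of $F_\infty=F\otimes\R$. Put
\[
F_\infty^1=\{x\in F_\infty:\Nm x=1\},\qquad x^\circ=x/(\Nm x)^{1/d},\qquad \|x\|=\max_{v\mid\infty}|x_v|.
\]
The dual group $\Xi$ of $F^1_\infty$ consists of the characters
\[
\xi(x)=\prod_{v\mid\infty}|x_v|^{id_vt_v}(x_v/|x_v|)^{k_v},\qquad d_v=[F_v:\R],\qquad \sum_v d_vt_v=0,
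\]
with $k_v\in\{0,1\}$ at real places and $k_v\in\Z$ at complex places. We set $|\xi|=\max_v(|t_v|+|k_v|)$.

A \emph{Hecke character modulo $\fq$} is a unitary character $\chi$ of the group of fractional ideals coprime to $\fq$ such that
\[
\chi((\alpha))=\chi_0(\alpha)\,\xi_\chi(\alpha^\circ)
\]
for a character $\chi_0$ of $(\OO/\fq)^\times$ and some $\xi_\chi\in\Xi$. Twists by $\Nm^{it}$ are excluded, so the family is discrete. We call $\chi$ primitive if $\chi_0$ is, and mark sums over primitive characters by a star. Throughout,
\[
q=\Nm\fq,\qquad \psi(\fq)=\sum_{\fd\mid\fq}\mu(\fq/\fd)\varphi(\fd).
\]
We call $\fq$ \emph{admissible} if $\psi(\fq)\neq0$, in which case $\psi(\fq)=q^{1+o(1)}$.

A \emph{weight} is a function $h$ on $\Xi$ which, for each $(k_v)$, extends holomorphically to $|\Im t_v|\leq1/10$ and is $O_A((1+|\xi|)^{-A})$ there for every $A$. An example is $\exp(-\sum_v(t_v^2+k_v^2))$. Let $\widehat h(x)=\int_\Xi h(\xi)\xi(x)\,d\xi$. Here $d\xi$ is dual to the Haar measure for which the volume of $F_\infty^1/\OO^\times$ is the reciprocal of the class number. If $F$ is $\Q$ or imaginary quadratic, then $\Xi$ is discrete, and the indicator function of $\xi=1$ is a weight. It selects ray class characters.

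For $j=1,2$ let $\pi_j$ be a cuspidal automorphic representation of $\GL_2(\mathbb{A}_F)$ with conductor $\fc_j$ and $L(s,\pi_j)=\sum\lambda_j(\fn)\Nm\fn^{-s}$. We always normalize the central character $\omega_j$ to be trivial on the diagonally embedded $\R_{>0}$.

\begin{theorem}\label{main}
There is $\delta>0$, depending only on $F$, with the following property. Let $h$ be a weight, and let $\fq$ be coprime to $\fc_1\fc_2$. Let $\fl=\fl_1/\fl_2$, where $\fl_1,\fl_2$ are integral ideals coprime to $\fq$ with $\Nm(\fl_1\fl_2)\leq q^\delta$. Then
\[
\sumstar_{\chi\bmod\fq}h(\xi_\chi)\chi(\fl)\,L(1/2,\pi_1\otimes\chi)\overline{L(1/2,\pi_2\otimes\chi)}=\psi(\fq)\mathcal M(\fl)+O_{\pi_1,\pi_2,h}(q^{1-\delta}),
\]
where
\[
\mathcal M(\fl)=\res_{s=0}\frac{q^{2s}}{s}\Bigl(\widehat h(1)\,\mathcal D_{12}(s,\fl)+\omega_1\overline{\omega_2}(\fq)\,\mathcal H(s)\,\mathcal D_{21}(s,\fl\fc_1/\fc_2)\Bigr)
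\]
and
\[
\mathcal D_{ij}(s,\fl)=\sum_{\substack{\fl\fm=\fn\\(\fm\fn,\fq)=1}}\frac{\lambda_i(\fm)\overline{\lambda_j(\fn)}}{\Nm(\fm\fn)^{1/2+s}}.
\]
The function $\mathcal H$, given in \eqref{defH}, does not depend on $\fq$ or $\fl$.
\end{theorem}

Apart from finitely many Euler factors, $\mathcal D_{12}(s,\fl)$ equals $L(1+2s,\pi_1\times\tilde\pi_2)/L(2+4s,\omega_1\overline{\omega_2})$. If $\pi_1\neq\pi_2$, the residue is therefore the value of the bracket at $s=0$. If $\pi_1=\pi_2$, then $\mathcal H(0)=\widehat h(1)$, and the leading term of $\mathcal M(\OO)$ is $4\widehat h(1)\log q\cdot\res_{s=0}\mathcal D_{11}(s,\OO)$.

The exponent $\delta$ is very small, and over $\Q$ it does not compete with the results quoted above. We do not treat Eisenstein series. The method also says nothing about the analogous moments over quadratic characters, where a power saving remains open.

\subsection{Selected applications}

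Rohrlich \cite{Ro} proved that every cusp form on $\GL(2)$ over a number field has infinitely many twists with non-zero central value, by averaging over specially chosen conductors. Over $\Q$, a positive proportion for each large prime conductor was obtained in \cite{BFKMMS}. The twist by $\chi(\fl)$ in Theorem \ref{main} leaves room for a mollifier, and gives a positive proportion in general.

\begin{theorem}\label{positive}
Let $\pi$ be a cuspidal automorphic representation of $\GL_2(\mathbb A_F)$. There are $c>0$ and a compact set $\Omega\subset\Xi$ such that, for every admissible $\fq$ of sufficiently large norm coprime to the conductor of $\pi$, at least $c\,\psi(\fq)$ primitive characters $\chi$ modulo $\fq$ with $\xi_\chi\in\Omega$ satisfy $L(1/2,\pi\otimes\chi)\neq0$.
\end{theorem}

The total number of primitive characters with $\xi_\chi\in\Omega$ is $O(\psi(\fq))$. The twist also allows us to prove simultaneous non-vanishing with no condition on root numbers, although the untwisted main term may vanish.

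\begin{theorem}\label{simultaneous}
For every admissible $\fq$ coprime to $\fc_1\fc_2$, of norm sufficiently large in terms of $\pi_1$ and $\pi_2$, there is a primitive character $\chi$ modulo $\fq$ with
\[
L(1/2,\pi_1\otimes\chi)\,L(1/2,\pi_2\otimes\chi)\neq0.
\]
\end{theorem}

If $F$ is imaginary quadratic, the characters in both theorems can be taken to be ray class characters. In particular, the results then apply to the values $L(E,\chi,1)$ for any elliptic curve $E/F$ attached to a cusp form. If $\OO^\times$ is infinite, the characters have infinite order in general, and a given admissible $\fq$ need not be the conductor of any ray class character.

\subsection{The methods}

Orthogonality reduces the problem to sums of $\lambda_1(m)\overline{\lambda_2(n)}$ over $m\equiv n\pmod\fq$, $m\neq n$, where $m$ and $n$ have norms $M\leq N$ and essentially $MN=q^2$. In \cite{BM} and its successors, a sharp spectral analysis covers $N$ up to about $q^{3/2}$, Weil's bound covers larger $N$, and bilinear forms in Kloosterman sums close the gap between the two.

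We move the dividing line down to $N=q^{1+2\eta}$, for an arbitrarily small $\eta>0$. Below this line any power saving for a single shifted convolution sum is enough, and we obtain one from mixing by an argument of Venkatesh \cite{Ve}. Above it, the functional equation produces Kloosterman sums whose arguments both have norm at most $q^{1-\eta}$. This division requires a bilinear estimate for almost complete sums. In return, it uses neither the Kuznetsov formula nor $\ell$-adic cohomology, and polynomial losses from units, ideal classes and levels do no harm.

\subsection{Bilinear forms in Kloosterman sums}

For $\mu,\nu\in(\fq\fD)^{-1}$ let
\[
S(\mu,\nu;\fq)=\sum_{x\in(\OO/\fq)^\times}e\bigl(\Tr(\mu x+\nu\bar x)\bigr).
\]
We say that $z\in(\OO/\fq)^\times$ has \emph{height at most $Z$} if $kz\equiv\kappa\pmod\fq$ for some rational integer $1\leq k\leq Z$ and some $\kappa\in\OO$ with $\|\kappa\|\leq Z$. The integer $k$ need not be coprime to $\fq$.

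\begin{theorem}\label{bilinear}
For every $\eta>0$ there is $\delta=\delta(F,\eta)>0$ such that the following holds for all $\fq$. Let $(a_\mu)$ and $(b_\nu)$ be supported on the non-zero elements $x\in(\fq\fD)^{-1}$ with $\|x\|\leq q^{-\eta}$, and let $z$ have height at most $Z$. Then
\[
\sum_{\mu,\nu}a_\mu b_\nu S(\mu,z\nu;\fq)\ll_{F,\eta}Zq^{1-\delta}\|a\|_2\|b\|_2.
\]
\end{theorem}

Plancherel's identity gives $q\|a\|_2\|b\|_2$. For $F=\Q$ and prime moduli, a saving in this range is due to Shkredov \cite{Shk}, using expansion in $\SL_2(\mathbb F_p)$ as in Bourgain's work \cite{Bo}. Pascadi \cite{Pa} developed the connection with representations of $\SL_2(\Z/q\Z)$ for composite $q$. The bounds of \cite{BP} for general moduli reach lengths up to $q^{7/12-\eps}$.

The natural group for Theorem \ref{bilinear} is $\SL_2(\OO/\fq)$, whose subgroup structure is complicated by subrings. Our observation is that this group can be avoided. We restrict its action on the projective line to the \emph{rational} subgroup $\SL_2(\Z)$. The restriction can contain many constituents of small level, but an archimedean argument shows that the relevant vectors are orthogonal to all of them. It then suffices to know the following statement about
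\[
n^+(t)=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad n^-(t)=\begin{pmatrix}1&0\\t&1\end{pmatrix}.
\]

\begin{prop}\label{words}
For every $A\geq1$ there is $j\in\mathbb N$ such that, for all positive integers $H$ and $r\leq H^A$, the congruence
\[
n^+(t_1)n^-(t_2)\cdots n^+(t_{2j-1})n^-(t_{2j})\equiv 1\pmod r
\]
has $O_A(H^{2j}r^{-3})$ solutions in integers $|t_i|\leq H$.
\end{prop}

Expansion of this kind for arbitrary moduli was recently established, in much greater generality, by Zhang \cite{Zh} in work on Zaremba's conjecture. We therefore claim novelty neither for Proposition \ref{words} nor for the case $F=\Q$ of Theorem \ref{bilinear}. We do give a short independent proof of the proposition. An induction on the size of $r$ reduces it to moduli with at most three prime factors, for which Helfgott's theorem \cite{He} suffices.

\section{Preliminaries}

We may assume throughout that $q$ is large. The letters $c$ and $C$ denote small and large positive constants that depend only on $F$ and may change from line to line. The number $\eps>0$ is small and will be fixed last, and the constant in $q^{O(\eps)}$ depends only on $F$. Other implied constants may depend on $\pi_1,\pi_2,\eps,\eta$. Their dependence on a weight is linear in finitely many of the constants in its decay condition. A fractional ideal is \emph{small} if it equals $\fl_1/\fl_2$ with $\fl_1,\fl_2$ integral, coprime to $\fq$ and of norm $\ll q^\eps$.

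\subsection{Lattice points and characters}

\begin{lemma}\label{lattice}
{\rm (a)} Let $\fa$ be a fractional ideal and $y\in F_\infty^\times$. The box $|x_v|\leq|y_v|$ contains $O(1+\Nm y/\Nm\fa)$ points of any coset of $\fa$, and $O(\Nm y/\Nm\fa)$ non-zero points of $\fa$.

{\rm (b)} Every ideal class contains a small integral ideal. There is a $\Q$-basis $\beta_1,\dots,\beta_d$ of $F$ consisting of elements of $\OO$ coprime to $\fq$ with $\|\beta_i\|\leq q^\eps$.
\end{lemma}

\begin{proof}
Non-zero elements of $\fa$ have norm at least $\Nm\fa$, and (a) follows by subdividing the box. For a fixed ideal $\fa$, M\"obius inversion shows that the number of $x\in\fa$ with $\|x\|\leq B$ and $(x\fa^{-1},\fq)=1$ is $c_\fa B^d\varphi(\fq)/q+O(q^{o(1)}B^{d-1})$, where $c_\fa>0$. A hyperplane contains only $O(B^{d-1})$ of these points. Taking $B=q^{\eps/d}$ gives (b).
\end{proof}

The group $\OO^\times$ is discrete and cocompact in $(\OO/\fd)^\times\times F_\infty^1$. Poisson summation, together with orthogonality on the class group, gives
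\begin{equation}\label{orth}
\sum_{\chi\bmod\fd}h(\xi_\chi)\chi(\fa)\overline{\chi_0}(z)\xi_\chi(x)=\varphi(\fd)\sum_{\substack{(\alpha)=\fa\\\alpha\equiv z\bmod\fd}}\widehat h(\alpha^\circ x)
\end{equation}
for $\fa$ coprime to $\fd$, $z\in(\OO/\fd)^\times$ and $x\in F^1_\infty$. Shifting $t_v$ by $i\log|x_v|/(10\max_w|\log|x_w||)$ in the definition of $\widehat h$, we find
\begin{equation}\label{decay}
\partial\,\widehat h(x)\ll_\partial\|x\|^{-1/10}
\end{equation}
for every invariant differential operator $\partial$ on $F^1_\infty$. By the unit theorem,
\begin{equation}\label{unitsum}
\sum_{u\in\OO^\times}\|ux\|^{-1/20}\ll1\qquad\text{uniformly in }x\in F^1_\infty.
\end{equation}
Once $\chi_0$ is given, $\xi_\chi$ lies in a coset of a fixed discrete subgroup of $\Xi$. Hence $O(\psi(\fq))$ primitive characters have $\xi_\chi$ in any given translate of a fixed compact set.

Choose a small integral ideal $\fb_0$ and $\varrho\in F$ with $(\varrho)=\fb_0(\fq\fD)^{-1}$. For $\chi$ modulo $\fq$ define
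\[
\tau(\chi)=\chi(\fb_0)\overline{\xi_\chi}(\varrho^\circ)\frac{g(\chi_0)}{\sqrt q},\qquad g(\chi_0)=\sum_{x\in(\OO/\fq)^\times}\chi_0(x)e(\Tr\varrho x).
\]
If $\chi$ is primitive, then $\tau(\chi)$ is, up to sign, the product of its non-archimedean root numbers, and $|\tau(\chi)|=1$. The usual local evaluation of Gau{\ss} sums shows that
\begin{equation}\label{gauss}
|g(\chi_0)|^2\leq\Nm\fd\qquad\text{if $\chi_0$ is defined modulo $\fd\mid\fq$.}
\end{equation}

\subsection{Automorphic $L$-functions}

Let $\pi$ be cuspidal, with conductor $\fc$, central character $\omega$ and coefficients $\lambda(\fn)$. Write $L(s,\pi)^{-1}=\sum\mu_\pi(\fn)\Nm\fn^{-s}$. By \cite{BB}, the Ramanujan conjecture holds at every place up to the exponent $\theta=7/64$. Combined with Rankin--Selberg theory for the Gelbart--Jacquet lift \cite{GJ}, this gives
\begin{equation}\label{coeff}
\lambda(\fn),\ \mu_\pi(\fn)\ll\Nm\fn^{\theta+\eps},\qquad\sum_{\Nm\fn\leq x}|\lambda(\fn)|^4\ll x^{1+\eps}.
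\end{equation}
The function $L(s,\pi_1\times\tilde\pi_2)$ has polynomial growth in vertical strips. It is holomorphic except for a simple pole at $s=1$ when $\pi_1=\pi_2$, and otherwise it does not vanish at $s=1$; see \cite{JS,Sha}.

If $\chi$ is primitive modulo $\fq$ and $(\fq,\fc)=1$, the functional equation \cite{JL} reads
\begin{equation}\label{FE}
L(1/2-s,\pi\otimes\chi)=\omega(\fq)\chi(\fc)\tau(\chi)^2q^{2s}\gamma_\pi(s,\xi_\chi)\,L(1/2+s,\tilde\pi\otimes\bar\chi).
\end{equation}
Here $\gamma_\pi(s,\xi_\chi)$ is $\Nm(\fc\fD^2)^sL_\infty(1/2+s,\tilde\pi\otimes\bar\chi)/L_\infty(1/2-s,\pi\otimes\chi)$ times a number of modulus one depending only on $\pi$ and $(k_v)$. It is holomorphic for $\Re s\geq-1/10$ and $|\Im t_v|\leq1/10$. By Stirling's formula it grows at most polynomially in $|s|$ and $|\xi|$ when $\Re s$ is bounded. The same holds for $\gamma^*_\pi(s,\xi)=\overline{\gamma_\pi(\bar s,\xi)}$, continued holomorphically from real $t_v$. Multiplication by either function thus takes weights to weights, at a cost polynomial in $s$. We put
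\begin{equation}\label{defH}
\mathcal H(s)=\int_\Xi h(\xi)\gamma_{\pi_1}(s,\xi)\gamma^*_{\pi_2}(s,\xi)\,d\xi.
\end{equation}

\section{The core argument}

\subsection{The main term}

Let $\fl$ be small, and write $\mathcal L_{ij}(s,\chi)=L(1/2+s,\pi_i\otimes\chi)L(1/2+s,\tilde\pi_j\otimes\bar\chi)$. By the residue theorem,
\[
\mathcal L_{12}(0,\chi)=\frac1{2\pi i}\int_{(2)}\bigl(\mathcal L_{12}(s,\chi)q^{2s}+\mathcal L_{12}(-s,\chi)q^{-2s}\bigr)e^{s^2}\frac{ds}s.
\]
The Gau{\ss} sums cancel when we apply \eqref{FE} to both factors:
\[
\mathcal L_{12}(-s,\chi)=\omega_1\overline{\omega_2}(\fq)\chi(\fc_1/\fc_2)q^{4s}\gamma_{\pi_1}(s,\xi_\chi)\gamma_{\pi_2}^*(s,\xi_\chi)\mathcal L_{21}(s,\chi).
\]
It is therefore enough to evaluate, for all $\pi_1,\pi_2$ and all small $\fl$,
\begin{equation}\label{defI}
\frac1{2\pi i}\int_{(2)}\ \sumstar_{\chi\bmod\fq}h_s(\xi_\chi)\chi(\fl)\mathcal L_{12}(s,\chi)q^{2s}e^{s^2}\frac{ds}s,
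\end{equation}
where $h_s$ is a family of weights, holomorphic in $\Re s\geq-1/10$ and of polynomial growth in vertical strips.

We expand the Dirichlet series and use \eqref{orth} in the form
\begin{equation}\label{orthprim}
\sumstar_{\chi\bmod\fq}h(\xi_\chi)\chi(\fa)=\sum_{\fd\mid\fq}\mu(\fq/\fd)\varphi(\fd)\sum_{\substack{(\alpha)=\fa\\\alpha\equiv1\bmod\fd}}\widehat h(\alpha^\circ).
\end{equation}
The terms with $\alpha=1$ contribute
\[
\frac{\psi(\fq)}{2\pi i}\int_{(2)}\widehat{h_s}(1)\mathcal D_{12}(s,\fl)q^{2s}e^{s^2}\frac{ds}s.
\]
The Euler factors of $\mathcal D_{12}(s,\fl)$ at $\fp\nmid\fq\fl_1\fl_2\fc_1\fc_2$ are those of $L(1+2s,\pi_1\times\tilde\pi_2)/L(2+4s,\omega_1\overline{\omega_2})$. At each remaining prime the correction is holomorphic and $O(1)$ in $\Re s\geq-1/10$, because $2\theta<4/5$. We move the contour to $\Re s=-1/10$. The pole at $s=0$ has order at most two, so the factor $e^{s^2}$ does not affect the residue, and we obtain
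\[
\psi(\fq)\res_{s=0}\frac{q^{2s}}s\widehat{h_s}(1)\mathcal D_{12}(s,\fl)+O(q^{4/5+O(\eps)}).
\]
The two expressions of this type add up to the main term of Theorem \ref{main}.

\subsection{The off-diagonal term}

In the terms with $\alpha\neq1$ we insert smooth dyadic partitions of unity, so that $\Nm\fm\asymp M$ and $\Nm\fn\asymp N$ with $M,N\geq1$. If $MN>q^{2+\eps}$, we move the contour far to the right, and the contribution is negligible. Otherwise we move it to $\Re s=\eps$ and truncate at $|\Im s|\leq\log q$. At the cost of a factor $q^{O(\eps)}$, it remains to estimate
\[
E(M,N)=\sum_{\fd\mid\fq}\frac{\mu(\fq/\fd)\varphi(\fd)}{\sqrt{MN}}\sum_{(\fm\fn,\fq)=1}\lambda_1(\fm)\overline{\lambda_2(\fn)}V_1\Bigl(\frac{\Nm\fm}M\Bigr)V_2\Bigl(\frac{\Nm\fn}N\Bigr)\sum_{\substack{(\alpha)=\fl\fm/\fn,\ \alpha\neq1\\\alpha\equiv1\bmod\fd}}\widehat h(\alpha^\circ).
\]
Here $h$ is a weight, and $V_1,V_2$ are supported in $[1/2,2]$ with $V_i^{(j)}\ll_j(\log q)^j$. The substitution $\alpha\mapsto1/\alpha$ replaces $(\pi_1,\pi_2,\fl)$ by $(\tilde\pi_2,\tilde\pi_1,\fl^{-1})$, so we may assume that $M\leq N$. The next two sections prove the following bounds.

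\begin{prop}\label{balanced}
There is $c_0=c_0(F)\in(0,1)$ such that $E(M,N)\ll q^{O(\eps)}(q+N)^{1-c_0}$ for $M\leq N\leq q^3$.
\end{prop}

\begin{prop}\label{unbalanced}
For every $\eta>0$ there is $\delta_1=\delta_1(F,\eta)>0$ such that $E(M,N)\ll q^{1-\delta_1+O(\eps)}$ whenever $N\geq q^{1+2\eta}$, $MN\leq q^{2+\eps}$, and $\eps$ is small enough in terms of $F$ and $\eta$.
\end{prop}

Take $\eta=c_0/4$. For $N\leq q^{1+2\eta}$, Proposition \ref{balanced} gives $q^{1-c_0/2+O(\eps)}$, and Proposition \ref{unbalanced} covers all larger $N$. Now fix $\eps$, in terms of $F$ only, so small that every error term is $O(q^{1-\eps})$. Theorem \ref{main} follows with $\delta=\eps$. \qed

\section{Shifted convolution sums}

\subsection{An individual bound}

Much stronger forms of the next lemma follow from spectral theory \cite{BH,Ma}. We include a proof along the lines of \cite{Ve} in order to have the exact uniformity that we need.

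\begin{lemma}\label{shifted}
Let $X,Z\geq1$, and let $\fa_1,\fa_2$ be integral ideals of norm at most $Z$. Let $W$ be a smooth function on $F_\infty\times F_\infty$ whose derivatives of order $j$ are $O_j(Z^j)$, and on whose support all coordinates have absolute value in $[1/Z,Z]$. Then, uniformly in $r\in\OO\setminus\{0\}$,
\[
\sum_{\substack{m\in\fa_1,\ n\in\fa_2\\m-n=r}}\lambda_1(m\fa_1^{-1})\overline{\lambda_2(n\fa_2^{-1})}\,W\Bigl(\frac mX,\frac nX\Bigr)\ll Z^CX^{d-c}.
\]
\end{lemma}

\begin{proof}
Let $G=\SL_2(F_\infty)$, and let $\Gamma$ be the principal congruence subgroup of level $\fr=\fa_1\fa_2\fc_1\fc_2\fD$. We give $\Gamma\backslash G$ its invariant probability measure. For a smooth function $\Psi$ on this space, let $\mathcal S(\Psi)$ be the maximum of the sup-norms of its Lie derivatives up to a sufficiently large order depending on $F$. The bounds towards the Ramanujan conjecture imply, uniformly in $\fr$, that
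\begin{equation}\label{mixing}
\int\Psi_1(xg)\Psi_2(x)\,dx=\int\Psi_1\int\Psi_2+O\bigl(\|g\|^{-c}\mathcal S(\Psi_1)\mathcal S(\Psi_2)\bigr);
\end{equation}
see \cite{CHH} and \cite[Section 2.5]{MV}. Write $a=\operatorname{diag}(X^{-1/2},X^{1/2})$, and let $\mathbb E_x$ denote the mean over $x\in F_\infty/\fr$. We claim that
\begin{equation}\label{horo}
\mathbb E_x\Psi(n^+(x)a)=\int\Psi+O\bigl(Z^CX^{-c}\mathcal S(\Psi)\bigr).
\end{equation}
This is Margulis' thickening argument. For small $\Delta$, take a non-negative bump function $w$ of mass one on the lower triangular subgroup, supported within distance $\Delta$ of the identity. Sum the function $n^+(x)b\mapsto w(b)$ over $n^+(\fr)\backslash\Gamma$, and normalize to obtain a function $\Phi$ on $\Gamma\backslash G$ of integral one. At most one term of the sum is non-zero at any point, since an element of $\OO$ that is small at all archimedean places vanishes. Hence $\mathcal S(\Phi)\ll(Z/\Delta)^C$. As $a^{-1}ba$ stays within $O(\Delta)$ of the identity, unfolding gives
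\[
\int\Psi(xa)\Phi(x)\,dx=\mathbb E_x\Psi(n^+(x)a)+O(\Delta\mathcal S(\Psi)).
\]
Now \eqref{horo} follows from \eqref{mixing} on taking $\Delta$ to be a small negative power of $X$.

Since $n=m-r$, we may replace $W(y_1,y_2)$ by $W_1(y_1)\overline{W_2(y_2)}$, where $W_1(y)=W(y,y-r/X)$ and $W_2$ is a suitable cut-off function. Consider the vector in $\pi_i$ that has Kirillov function $(\Nm y)^{1/2}W_i(y)$ at infinity and is the new vector at the finite places. Translating it by a suitable diagonal matrix at the finite places gives a function $\phi_i$ on $\Gamma\backslash G$ with
\[
\phi_i(n^+(x)a)=\Bigl(\frac{\Nm\fa_i}{X^d}\Bigr)^{1/2}\sum_{m\in\fa_i}\lambda_i(m\fa_i^{-1})W_i(m/X)e(\Tr mx).
\]
The Lie algebra acts on the Kirillov model by differential operators whose coefficients are Laurent polynomials in the $y_v$ and $\bar y_v$. The sup-norm of a cusp form of fixed level is bounded by an $L^2$-Sobolev norm, and translation does not change it; see \cite[Section 2]{BH} and \cite[Section 2.4]{MV}. Therefore $\mathcal S(\phi_i)\ll Z^C$.

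Put $\Psi=\phi_1\overline{\phi_2}-\int\phi_1\overline{\phi_2}$. As $r\neq0$, the sum in the lemma has absolute value at most $X^d|I|$, where
\[
I=\mathbb E_x\Psi(n^+(x)a)e(-\Tr rx).
\]
For real $t$ we have $a\,n^+(t)=n^+(t/X)a$. So $I$ is unchanged if we replace $\Psi$ by
\[
\Psi_T(g)=\frac1T\int_0^T\Psi(g\,n^+(t))e(-t\Tr r/X)\,dt,\qquad T\geq1.
\]
We apply the Cauchy--Schwarz inequality, then \eqref{horo} to $|\Psi_T|^2$, and then \eqref{mixing}:
\[
|I|^2\leq\int|\Psi_T|^2+O\bigl((ZT)^CX^{-c}\bigr)\ll Z^C(T^{-c}+T^CX^{-c}).
\]
It remains to take for $T$ a small power of $X$.
\end{proof}

\subsection{Proof of Proposition \ref{balanced}}

Fix $\fd\mid\fq$ and write $D=\Nm\fd$. Fix also the class of $\fn$, and choose a small integral ideal $\fb$ such that $\fb\fl_2\fn$ is principal. Put $\fa_i=\fb\fl_i$. If $n$ generates $\fa_2\fn$, then $m=\alpha n$ generates $\fa_1\fm$, and the conditions on $\alpha$ become $0\neq m-n\in\fd$.

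Choose $w\in C_c^\infty(F^1_\infty)$ with $\sum_{u\in\OO^\times}w(ux)=1$. Let $\lambda_i^*$ be the restriction of $\lambda_i$ to ideals coprime to $\fq$. Up to sign, the part of $E(M,N)$ under consideration is $\sum_{u\in\OO^\times}E_u$, where
\[
E_u=\frac{\varphi(\fd)}{\sqrt{MN}}\sum_{\substack{m\in\fa_1,\ n\in\fa_2\\0\neq m-n\in\fd}}\lambda_1^*(m\fa_1^{-1})\overline{\lambda_2^*(n\fa_2^{-1})}\,U(m,n)
\]
and
\[
U(m,n)=V_1\Bigl(\frac{\Nm m}{M\Nm\fa_1}\Bigr)V_2\Bigl(\frac{\Nm n}{N\Nm\fa_2}\Bigr)w(n^\circ)\,w\Bigl(\frac{m^\circ}{un^\circ}\Bigr)\widehat h\Bigl(\frac{m^\circ}{n^\circ}\Bigr).
\]
Each ideal has $O(1)$ generators $m$ or $n$ that occur in $E_u$. We bound $E_u$ in two ways, in terms of $Y=\|u\|N/M\geq1$.

By Lemma \ref{lattice}(a), each $m$ is paired with at most $q^{O(\eps)}(1+N/D)$ values of $n$, and conversely. H\"older's inequality with exponents $4/3$ and $4$, together with \eqref{coeff} and \eqref{decay}, yields
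\begin{equation}\label{first}
E_u\ll q^{O(\eps)}\frac{D+N}{\sqrt{MN}}M^{3/4}N^{1/4}\|u\|^{-1/10}\leq q^{O(\eps)}(q+N)Y^{-1/10}.
\end{equation}

For the second bound, put $X=N^{1/d}$ and fix $r=m-n$. Since $\|r\|\ll q^{O(\eps)}YX$, Lemma \ref{lattice}(a) leaves $O(q^{O(\eps)}Y^dN/D)$ choices for $r$. We remove the coprimality conditions by
\[
\lambda_i^*(\fm)=\sum_{\ff_i\mid(\fm,\fq^2)}\mu_{\pi_i}(\ff_i)\lambda_i(\fm/\ff_i).
\]
There are $O(q^\eps)$ pairs $(\ff_1,\ff_2)$. For each of them write $f=\Nm(\ff_1\ff_2)$. We estimate the sum over $m\in\fa_1\ff_1$, $n\in\fa_2\ff_2$ either by the Cauchy--Schwarz inequality or by Lemma \ref{shifted} with $Z=(q^\eps Yf)^C$. Including the factors $\mu_{\pi_i}(\ff_i)$, this gives
\[
q^{O(\eps)}f^\theta\min\bigl(Nf^{-1/2},(Yf)^CN^{1-c}\bigr).
\]
As $\theta<1/2$, this is $O(q^{O(\eps)}Y^CN^{1-c})$ with a smaller $c$, uniformly in $f$. Summing over $r$, we obtain
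\begin{equation}\label{second}
E_u\ll q^{O(\eps)}Y^CN^{1-c}.
\end{equation}
A weighted geometric mean of \eqref{first} and \eqref{second} gives $E_u\ll q^{O(\eps)}Y^{-1/20}(q+N)^{1-c_0}$. The proposition follows from \eqref{unitsum}. \qed

\section{The unbalanced range}

In this section we assume Theorem \ref{bilinear}. We first express it in terms of Hecke characters.

\begin{lemma}\label{rootnumber}
For every $\eta>0$ there is $\delta_1=\delta_1(F,\eta)>0$ such that the following holds for all sufficiently small $\eps$. Let $(a_\fm)$ and $(b_\fn)$ be supported on integral ideals coprime to $\fq$ of norm at most $q^{1-\eta}$. Let $\fl$ be small and let $h$ be a weight. Then
\[
\sumstar_{\chi\bmod\fq}h(\xi_\chi)\chi(\fl)\overline{\tau(\chi)}^2\sum_{\fm,\fn}a_\fm b_\fn\chi(\fm\fn)\ll q^{1-\delta_1+O(\eps)}\|a\|_2\|b\|_2.
\]
\end{lemma}

\begin{proof}
By M\"obius inversion it suffices to bound the sum over all $\chi$ modulo a fixed $\fd\mid\fq$, with $\tau(\chi)$ still defined modulo $\fq$. Write $D=\Nm\fd$. We may also fix the classes of $\fm$ and $\fn$, and write $\fm\fb_1=(m)$ and $\fn\fb_2=(n)$ with small integral $\fb_1,\fb_2$. Put
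\[
\mu=m\varrho,\qquad\nu=n\varrho.
\]
By the unit theorem we can choose the generators so that $\mu^\circ$ and $\nu^\circ$ lie in a fixed compact set. Then $\mu,\nu\in(\fq\fD)^{-1}$ are non-zero and have norm at most $q^{-\eta+O(\eps)}$, so $\|\mu\|,\|\nu\|\leq q^{-\eta/(2d)}$. In particular, the elements $m$ are distinct modulo $\fq$, and so are the elements $n$.

Opening the Gau{\ss} sums and applying \eqref{orth}, we arrive at
\[
\sum_\kappa\sum_{\fm,\fn}a_\fm b_\fn\,\widehat h\bigl((\kappa\mu\nu)^\circ\bigr)K(\kappa mn),\qquad K(t)=\frac{\varphi(\fd)}q\sum_{\substack{x,y\in(\OO/\fq)^\times\\xy\equiv t\bmod\fd}}e\bigl(-\Tr\varrho(x+y)\bigr).
\]
Here $\kappa$ runs over the generators of $\fl/(\fb_0^2\fb_1\fb_2)$. Since $(\mu\nu)^\circ$ lies in a fixed compact set, Fourier inversion on $F_\infty^1$ and \eqref{decay} separate $\mu$ from $\nu$ in $\widehat h$. This replaces $\widehat h$ by a factor $O(\|\kappa^\circ\|^{-1/10})$, and multiplies $a_\fm$ and $b_\fn$ by numbers of modulus one.

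We bound the operator norm of the matrix $(K(\kappa mn))$ in two ways. First, the multiplicative Fourier coefficients of $K$ on $(\OO/\fq)^\times$ have absolute value $\varphi(\fq)|g(\chi_0)|^2/q$ if $\chi_0$ is defined modulo $\fd$, and they vanish otherwise. By \eqref{gauss} the norm is at most $D$. Second,
\[
K(\kappa mn)=\frac{\varphi(\fd)}q\sum_{\substack{z\in(\OO/\fq)^\times\\z\equiv\kappa\bmod\fd}}S(\mu,z\nu;\fq),
\]
and this sum has $\varphi(\fq)/\varphi(\fd)$ terms. For $k=\Nm(\fl_2\fb_0^2\fb_1\fb_2)\,q/D$ we have $k\kappa\in\OO$ and $kz\equiv k\kappa\pmod\fq$. So each $z$ has height at most $q^{1+O(\eps)}D^{-1}\|\kappa^\circ\|$. Theorem \ref{bilinear} now bounds the norm by $O(q^{2-\delta+O(\eps)}D^{-1}\|\kappa^\circ\|)$, with $\delta=\delta(F,\eta/(2d))$.

The geometric mean of the two bounds, with weights $19/20$ and $1/20$, is
\[
\ll q^{1-\delta/20+O(\eps)}\|\kappa^\circ\|^{1/20}.
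\]
The sum over $\kappa$ converges by \eqref{unitsum}, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{unbalanced}]
We have $N/M\geq q^{4\eta-\eps}$, so the condition $\alpha\neq1$ holds automatically. By \eqref{orthprim},
\[
E(M,N)=\sumstar_{\chi\bmod\fq}h(\xi_\chi)\chi(\fl)\sum_\fm\frac{\lambda_1(\fm)\chi(\fm)}{\sqrt M}V_1\Bigl(\frac{\Nm\fm}M\Bigr)\sum_\fn\frac{\overline{\lambda_2(\fn)\chi(\fn)}}{\sqrt N}V_2\Bigl(\frac{\Nm\fn}N\Bigr).
\]
Let $\widetilde V_2$ be the Mellin transform of $V_2$. By the complex conjugate of \eqref{FE}, the last sum equals
\[
\overline{\omega_2(\fq)\chi(\fc_2)\tau(\chi)^2}\,\frac1{2\pi i}\int_{(2)}\widetilde V_2(1/2-s)\gamma^*_{\pi_2}(s,\xi_\chi)\sum_\fn\frac{\lambda_2(\fn)\chi(\fn)}{\Nm\fn^{1/2}}\Bigl(\frac{q^2}{N\Nm\fn}\Bigr)^sds.
\]
The terms with $\Nm\fn>q^{1-\eta}$ are negligible, as we see by moving the contour to the right. For the other terms we move it to $\Re s=0$. Since also $2M\leq q^{1-\eta}$, Lemma \ref{rootnumber} applies for each $s$, with the weight $h\gamma^*_{\pi_2}$ and the small ideal $\fl/\fc_2$. Both coefficient sequences have norm $O(q^\eps)$ by \eqref{coeff}, and the proposition follows.
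\end{proof}

\section{Proof of Theorem \ref{bilinear}}

Write $G_r=\SL_2(\Z/r\Z)$, so that $|G_r|\asymp r^3$. The \emph{level} of an irreducible representation of $G_q$ is the least $r\mid q$ such that it factors through $G_r$. We recall the following standard fact.

\begin{lemma}\label{dimension}
An irreducible representation $\rho$ of level $r$ has dimension at least $r^{1-o(1)}$.
\end{lemma}

\begin{proof}
The conjugates of $n^+(p^{k-1})$ generate the kernel of $G_{p^k}\to G_{p^{k-1}}$. This is clear for $k=1$. For $k\geq2$ it holds because the conjugates of $\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$ span $\mathfrak{sl}_2(\mathbb F_p)$. Factoring $\rho$ as a tensor product over the primes, we see that $\rho(n^+(1))$ has a primitive $r$-th root of unity $\zeta$ as an eigenvalue. Conjugation by diagonal matrices shows that all $\zeta^{t^2}$ with $(t,r)=1$ are eigenvalues too.
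\end{proof}

We now deduce Theorem \ref{bilinear} from Proposition \ref{words}. We first reduce to the case
\begin{equation}\label{trace}
\Tr\mu\neq0\quad\text{whenever }a_\mu\neq0.
\end{equation}
Let $\beta_1,\dots,\beta_d$ be as in Lemma \ref{lattice}(b). Every $\mu\neq0$ has $\Tr(\beta_i\mu)\neq0$ for some $i$, and we split $(a_\mu)$ into $d$ parts accordingly. For $\beta=\beta_i$ we have $S(\mu,z\nu;\fq)=S(\beta\mu,z\bar\beta\nu;\fq)$. The pair $(k\Nm\beta,\ \kappa\Nm\beta/\beta)$ shows that $z\bar\beta$ has height at most $Zq^{d\eps}$. Since $\eps$ may be taken arbitrarily small here, the reduction only halves $\eta$ and decreases $\delta$.

Let $R=\OO/\fq$ and $\Delta=q^{-\eta}$. The projective line $\mathbb P^1(R)$ is the set of unimodular pairs in $R^2$ modulo $R^\times$. Define two functions on it by
\[
f([x:1])=\sum_\mu a_\mu e(\Tr\mu x),\qquad g([1:y])=\sum_\nu\overline{b_\nu}\,e(-\Tr z\nu y)\qquad(x,y\in R),
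\]
each extended by zero outside the indicated chart. The two charts meet in the points $[x:1]=[1:\bar x]$ with $x\in R^\times$. Hence our bilinear form is the inner product $\langle f,g\rangle$ in $\ell^2(\mathbb P^1(R))$. For large $q$, distinct $\mu$ define distinct additive characters of $R$, and likewise for $\nu$. Therefore
\[
\|f\|_2\|g\|_2=q\|a\|_2\|b\|_2.
\]
This already proves the theorem if $Z>\Delta^{-1/4}$, so assume that $Z\leq\Delta^{-1/4}$.

The group $\SL_2(\Z)$ acts unitarily on $\ell^2(\mathbb P^1(R))$, and the action factors through $G_q$. The matrix $n^+(t)$ translates the first chart by $t$, and $n^-(t)$ does the same on the second. Put $H=\lceil\Delta^{-1/4}\rceil$ and
\[
P=\frac1{2H+1}\sum_{|t|\leq H}n^+(kt),\qquad Q=\frac1{2H+1}\sum_{|t|\leq H}n^-(kt).
\]
These operators are self-adjoint contractions. For $|t|\leq H$, both $e(kt\Tr\mu)$ and $e(\Tr ktz\nu)=e(t\Tr\kappa\nu)$ are $1+O(\Delta^{1/2})$. Thus $Pf$ is close to $f$ and $Qg$ is close to $g$, and
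\begin{equation}\label{invariance}
\langle f,g\rangle=\langle QPf,g\rangle+O(\Delta^{1/2}\|f\|_2\|g\|_2).
\end{equation}

The function $f$ is a sum of eigenvectors of $n^+(1)$, with eigenvalues $e(-\Tr\mu)$. By \eqref{trace} we have $0<|\Tr\mu|\leq d\Delta$, so these eigenvalues are roots of unity of order at least $1/(d\Delta)$. Consequently \emph{$f$ is orthogonal to every irreducible constituent of level less than $1/(d\Delta)$.}

Let $\rho$ be irreducible of level $r\mid q$, and take $j$ from Proposition \ref{words} with $A=1+4/\eta$. The element $(PQ^2P)^j$ has non-negative trace in every unitary representation. Its trace in the regular representation of $G_r$ is $|G_r|$ times the coefficient of the identity in $(P^2Q^2)^j$. Now $P^2$ and $Q^2$ are combinations of the $n^\pm(t)$ with $|t|\leq2kH$, with coefficients between $0$ and $1/H$. So Proposition \ref{words} gives
\[
\dim\rho\cdot\|\rho(QP)\|^{2j}\leq\dim\rho\cdot\tr\rho(PQ^2P)^j\ll r^3H^{-2j}(kH)^{2j}r^{-3}=k^{2j}.
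\]
By Lemma \ref{dimension}, $\|\rho(QP)\|\ll kr^{-1/(4j)}$. It follows that $\|QPf\|_2\ll Z\Delta^{1/(4j)}\|f\|_2$, and \eqref{invariance} completes the proof. \qed

\section{Products of unipotent matrices}

In this section we prove Proposition \ref{words}. Implied constants depend only on $A$.

\subsection{Preliminaries}

Let $P$ and $Q$ now be the uniform probability measures on the matrices $n^+(t)$ and $n^-(t)$ with $|t|\leq H$. Put $\sigma=P*Q*Q*P$, and let $\Theta_j(H,r)$ be the mass that $\sigma^{*j}$ gives to the identity of $G_r$. This is also the mass of the identity under $(P*P*Q*Q)^{*j}$. Since $P*P$ gives mass $\gg1/H$ to each $n^+(t)$ with $|t|\leq H$, and likewise for $Q*Q$, it suffices to find $j=j(A)$ with
\begin{equation}\label{goal}
\Theta_j(H,r)\ll r^{-3}\qquad(r\leq H^A).
\end{equation}
By Fourier inversion on $G_r$,
\begin{equation}\label{plancherel}
\Theta_j(H,r)=\frac1{|G_r|}\sum_\rho\dim\rho\cdot\tr\rho(\sigma)^j,\qquad0\leq\rho(\sigma)\leq1.
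\end{equation}
In particular $\Theta_j$ is non-increasing in $j$. It is also clear that
\begin{equation}\label{divisor}
\Theta_j(H,r)\leq\Theta_j(H,m)\qquad\text{for }m\mid r.
\end{equation}
The multiplicity argument of Sarnak and Xue \cite{SX} shows that a weaker bound than \eqref{goal} is enough.

\begin{lemma}\label{improve}
If $\Theta_j(H,r)\ll r^{-9/4}$ for all $H$ and all $r\leq H^A$, then $\Theta_{25j}(H,r)\ll r^{-3}$ in the same range.
\end{lemma}

\begin{proof}
Let $\rho$ have level $m\mid r$. By \eqref{plancherel} for the modulus $m$ and Lemma \ref{dimension}, we have $\|\rho(\sigma)\|^j\ll m^{3/4}/\dim\rho\ll m^{-1/5}$. The squares of the dimensions of the representations of level $m$ add up to at most $m^3$. Hence $\Theta_{25j}(H,r)\ll r^{-3}\sum_{m\mid r}m^{3-5}\ll r^{-3}$.
\end{proof}

\subsection{Moduli without small prime factors}

We use two known results.

\emph{Helfgott's theorem} \cite[Key Proposition]{He}. For every $\gamma>0$ there is $n$ such that, for every prime $p$, every symmetric generating set $B\ni1$ of $G_p$ with $|B|\geq p^\gamma$ satisfies $B^n=G_p$.

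\emph{The weighted Balog--Szemer\'edi--Gowers theorem} (\cite{BG}, \cite[Lemma 1.4.1]{Ta}). Let $\nu$ be a symmetric probability measure on a finite group, let $K\geq2$, and suppose that $\|\nu*\nu\|_2>\|\nu\|_2/K$. Then there are a symmetric set $B\ni1$ and a group element $g$ such that $\nu(gB)\geq K^{-C}$ and $|B^n|\leq K^{Cn}\|\nu\|_2^{-2}$ for all $n\geq1$. The constant $C$ is absolute.

The next lemma lets us add one prime at a time. Arguments of this type appear in \cite{BV}.

\begin{lemma}\label{glue}
Let $p\geq5$ be prime and $m\geq1$. Let $B\ni1$ be a symmetric subset of $G_{mp}$ that surjects onto both $G_m$ and $G_p$. Then $B^n=G_{mp}$ for an absolute constant $n$.
\end{lemma}

\begin{proof}
Let $L$ be the kernel of $G_{mp}\to G_m$. It suffices to cover $L$ by a bounded power of $B$. Choose a section $s:G_m\to B$. Then $L\cap B^3$ contains all elements $s(x)s(y)s(xy)^{-1}$. It also contains $b\,s(b\bmod m)^{-1}$ for every $b\in B$.

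Suppose first that $p\nmid m$, so that $L=G_p$. If $L\cap B^3\subset\{\pm1\}$, then $s$ induces a surjective homomorphism $G_m\to\mathrm{PSL}_2(\mathbb F_p)$. This is impossible, because the target is not a composition factor of $G_m$. So $B^3$ contains a non-central element of $L$, and $B^5$ contains its conjugacy class. That class generates $L$ and has at least $p$ elements, and Helfgott's theorem applies.

Now suppose that $p\mid m$. Then $L\cong\mathfrak{sl}_2(\mathbb F_p)$, and conjugation acts through the adjoint representation of $G_p$. Let $x=n^+(1)$. On $L$ we have $\sum_{i=0}^{p-1}\Ad(x)^i=(\Ad(x)-1)^{p-1}=0$. Hence $(xy)^m=x^m\neq1$ for every $y\in L$, although $x$ has order $m$ in $G_m$. So $s$ is not a homomorphism, and $L\cap B^3$ contains some $Y\neq0$.

The orbit of $Y$ lies in $B^5$. After conjugating, we may assume that the lower left entry $y_{21}$ of $Y$ is non-zero. Then
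\[
\bigl(\Ad(n^+(t))-1\bigr)\bigl(\Ad(n^+(1))-1\bigr)Y=\begin{pmatrix}0&-2y_{21}t\\0&0\end{pmatrix}\qquad(t\in\mathbb F_p),
\]
so $B^{20}$ contains a full line of nilpotent matrices. Three conjugates of this line span $L$.
\end{proof}

\begin{lemma}\label{rough}
For every $A\geq1$ there is $j$ such that $\Theta_j(H,r)\ll r^{-5/2}$ whenever $r\leq H^A$ and all prime factors of $r$ exceed $r^{1/4}$.
\end{lemma}

\begin{proof}
We follow Bourgain and Gamburd \cite{BG}. Let $\eps_0>0$ be small in terms of $A$. We may assume that $r$ is large. The $\ell^2$-norm of a probability measure on $G_r$ lies between $r^{-3/2}$ and $1$. So there is $i\leq2/\eps_0$ such that $\nu=\sigma^{*2^i}$ satisfies $\|\nu*\nu\|_2>r^{-\eps_0}\|\nu\|_2$. Let $B$ be the set provided by the Balog--Szemer\'edi--Gowers theorem with $K=r^{\eps_0}$.

Let $p\mid r$, and let $J$ be a proper subgroup of $G_p$. We claim that the image of $\nu$ in $G_p$ gives mass $O(1/H+1/p)$ to each left coset of $J$. A random word with law $\nu$ ends in $n^-(t)n^+(t')$. If $n^+(1)\notin J$, then for fixed other letters at most one class of $t'$ modulo $p$ puts the word into the coset. If $n^+(1)\in J$, then the last letter is irrelevant and $n^-(1)\notin J$, so the same argument applies to $t$. This proves the claim.

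Put $\gamma=\min(1/A,1/4)$, so that $1/H+1/p\ll r^{-\gamma}$. If $\eps_0$ is small, the claim shows that $B$ generates $G_p$ modulo $p$ and has at least $p^{\gamma/2}$ elements there. By Helfgott's theorem, a bounded power of $B$ surjects onto $G_p$. Since $r$ has at most three prime factors counted with multiplicity, Lemma \ref{glue} gives $B^n=G_r$, where $n$ depends on $A$ but not on $\eps_0$. Thus
\[
\Theta_{2^{i+1}}(H,r)=\|\nu\|_2^2\ll r^{-3+Cn\eps_0},
\]
and the lemma follows if $\eps_0$ is small enough.
\end{proof}

\subsection{Induction on the size of the modulus}

We first prove \eqref{goal} for $A=1$. If $r\leq H$, then $P*P$ and $Q*Q$ give mass $O(1/r)$ to each element of $G_r$. Let $\nu_\pm$ be the law of $n^\pm(x)n^\mp(y)n^\pm(z)$ for uniformly distributed $x,y,z$ modulo $r$. This product determines $y$ and $xy$, and once $x$ is known it determines $z$. So it has at most $(y,r)$ representations. By the Cauchy--Schwarz inequality,
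\[
\Theta_3(H,r)\ll\|\nu_+\|_2\|\nu_-\|_2\leq r^{-4}\sum_{y\bmod r}(y,r)\ll r^{-9/4},
\]
and Lemma \ref{improve} applies.

Now assume \eqref{goal} for some $A$, and let $r\leq H^{1.01A}$. Write $r=r_1r_2$, where the prime factors of $r_1$ exceed $r^{1/4}$ and those of $r_2$ do not. Let $j$ be large in terms of $A$.

If $r_2\geq r^{1/100}$, then $r_2$ has a divisor $m$ in $[r^{1/100},r^{1/4}]$: either one of its prime factors lies in this range, or a partial product of them does. Then $r^{3/4}\leq r/m\leq H^A$. By \eqref{divisor} and the induction hypothesis,
\[
\Theta_j(H,r)\leq\Theta_j(H,r/m)\ll r^{-9/4}.
\]
If $r_2<r^{1/100}$, then \eqref{divisor} and Lemma \ref{rough} give $\Theta_j(H,r)\ll r_1^{-5/2}\leq r^{-9/4}$.

By Lemma \ref{improve}, \eqref{goal} holds for $1.01A$. By induction it holds for every $A$. \qed

\section{Proof of Theorem \ref{positive}}

Let $h\geq0$ be a weight with $\widehat h(1)>0$, and let $\fc$ be the conductor of $\pi$. If $\Xi$ is discrete, we take for $h$ the indicator function of $\xi=1$, here and in the next section.

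\subsection{The first moment}

After decreasing $\delta$ if necessary, we have
\begin{equation}\label{firstmoment}
\sumstar_{\chi\bmod\fq}h(\xi_\chi)\chi(\fl)L(1/2,\pi\otimes\chi)=\psi(\fq)\widehat h(1)\mathbf 1_{\fl=\OO}+O(q^{1-\delta})
\end{equation}
for integral $\fl$ coprime to $\fq$ with $\Nm\fl\leq q^\delta$. To see this, let $\fl$ be small and integral, and write
\[
L(1/2,\pi\otimes\chi)=\frac1{2\pi i}\int_{(2)}\bigl(L(1/2+s,\pi\otimes\chi)q^{5s/4}+L(1/2-s,\pi\otimes\chi)q^{-5s/4}\bigr)e^{s^2}\frac{ds}s.
\]
To the second term we apply \eqref{FE}. The resulting series can be truncated at norm $q^{4/5}$, after which we move the contour to $\Re s=\eps$. The complex conjugate of Lemma \ref{rootnumber}, with $(a_\fm)$ supported on $\fm=\OO$, bounds its contribution by $q^{1-c+O(\eps)}$.

To the first term we apply \eqref{orthprim}. The element $\alpha=1$ gives the main term, with a negligible error. Consider the other $\alpha\in1+\fd$, and write $D=\Nm\fd$. We group them according to $\Nm\alpha\asymp M\leq q^{5/4+O(\eps)}$ and to a unit $u$ such that $\alpha^\circ/u$ lies in a fixed compact set. Each group has $O(1+M/D)$ elements. It is empty unless $D\leq\Nm(\alpha-1)\ll M\|u\|^d$. By \eqref{coeff} and \eqref{decay} it contributes
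\[
\ll q^{O(\eps)}(D+M)M^{\theta-1/2}\|u\|^{-1/10}\ll q^{O(\eps)}\bigl(D^{1-1/(20d)}+q^{4/5}\bigr)\|u\|^{-1/20}.
\]
Summing over the groups proves \eqref{firstmoment}.

\subsection{Mollification}

We use a smooth cut-off, as in \cite[Appendix D]{GT}, so that no zero-free region is needed. Fix a real function $g\in C_c^\infty((-\delta/4,\delta/4))$ with $g(0)=1$, and put
\[
B(\chi)=\sum_{(\fl,\fq)=1}x_\fl\chi(\fl),\qquad x_\fl=\frac{\mu_\pi(\fl)}{\Nm\fl^{1/2}}\,g\Bigl(\frac{\log\Nm\fl}{\log q}\Bigr).
\]
Then $\sum|x_\fl|\ll q^{\delta/4}$, and \eqref{firstmoment} gives
\begin{equation}\label{moll1}
\sumstar_{\chi\bmod\fq}h(\xi_\chi)B(\chi)L(1/2,\pi\otimes\chi)\sim\psi(\fq)\widehat h(1).
\end{equation}
We claim that
\begin{equation}\label{moll2}
\sumstar_{\chi\bmod\fq}h(\xi_\chi)|B(\chi)L(1/2,\pi\otimes\chi)|^2\ll\psi(\fq).
\end{equation}
Apply Theorem \ref{main} with $\pi_1=\pi_2=\pi$, and write the residue as an integral over the circle $|s|=1/(2\log q)$. It is then enough to show that
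\[
\mathcal E(s)=\sum_{\fl_1,\fl_2}x_{\fl_1}\overline{x_{\fl_2}}\,\mathcal D_{11}(s,\fl_1/\fl_2)
\]
is bounded on this circle.

Write $g(x)=\int_\R G(t)e^{-(1+it)x}dt$ with a Schwartz function $G$, and put $z_i=(1+it_i)/\log q$. Let $R(w)$ be $L(1+w,\pi\times\tilde\pi)$ with the Euler factors at $\fq\fc$ removed. For $\Re s>0$, a comparison of Euler products gives
\begin{equation}\label{ratio}
\mathcal E(s)=\iint G(t_1)G(t_2)\frac{R(2s)R(z_1+z_2)}{R(s+z_1)R(s+z_2)}\mathcal A(s,z_1,z_2)\,dt_1\,dt_2.
\end{equation}
Here $\mathcal A$ is an Euler product over $\fp\nmid\fq$. When all real parts are at least $-1/100$, its factors are $O(1)$ for $\fp\mid\fc$ and $1+O(\Nm\fp^{-3/2})$ otherwise. So $\mathcal A$ is holomorphic and bounded there.

The Dirichlet series $-R'/R$ has non-negative coefficients. Hence $R'(w)/R(w)\ll1/\Re w$ for $\Re w>0$, uniformly in $\fq$. Integrating along a hyperbolic geodesic in the right half-plane gives
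\[
\Bigl|\frac{R(w)}{R(1/\log q)}\Bigr|^{\pm1}\leq(2+|w|\log q)^{O(1)}\qquad\text{for }\Re w\geq\frac1{4\log q}.
\]
In particular, \eqref{ratio} continues meromorphically to $\Re s>-3/(4\log q)$. On our circle we also have $R(2s)\ll R(1/\log q)$. Indeed, the full $L$-function has a simple pole, and the product of the omitted factors has logarithmic derivative $O(\log q)$ near $w=0$. The quotient in \eqref{ratio} is therefore bounded by a polynomial in $t_1,t_2$, uniformly in $\fq$. This proves \eqref{moll2}.

By \eqref{moll1}, \eqref{moll2} and the Cauchy--Schwarz inequality, the sum of $h(\xi_\chi)$ over the primitive $\chi$ with $L(1/2,\pi\otimes\chi)\neq0$ is $\gg\psi(\fq)$. The characters with $|\xi_\chi|>T$ contribute only $O(\psi(\fq)/T)$, and the theorem follows. \qed

\section{Proof of Theorem \ref{simultaneous}}

By Theorem \ref{positive} we may assume that $\pi_1\neq\pi_2$. Take $h$ as in the previous section, and suppose that the product of the two central values vanishes whenever $h(\xi_\chi)\neq0$. Then Theorem \ref{main} gives
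\begin{equation}\label{vanish}
\mathcal M(\fl)\ll q^{-\delta+o(1)}
\end{equation}
for all integral $\fl$ coprime to $\fq$ with $\Nm\fl\leq q^\delta$.

Write $\mathcal M(\OO)=\mathcal M_1+\mathcal M_2$, where $\mathcal M_1=\widehat h(1)\mathcal D_{12}(0,\OO)$. We have $L(1,\pi_1\times\tilde\pi_2)\neq0$. Each factor $\sum_k\lambda_1(\fp^k)\overline{\lambda_2(\fp^k)}\Nm\fp^{-k}$ is a quotient of finitely many terms $1-x$ with $|x|\leq\Nm\fp^{2\theta-1}$, so it is bounded above and away from zero. Hence $|\mathcal M_1|=q^{o(1)}$, and \eqref{vanish} gives $\mathcal M_2=-\mathcal M_1(1+O(q^{-\delta+o(1)}))$.

Let $\fp\nmid\fq\fc_1\fc_2$ be a prime of norm $p\leq q^{\delta/2}$. Twisting by $\fp$ changes only the Euler factor at $\fp$, and we find
\[
\sqrt p\,\mathcal M(\fp)=\mathcal M_1\bigl(\overline{\lambda_2(\fp)}+O(p^{-1/2})\bigr)+\mathcal M_2\bigl(\overline{\lambda_1(\fp)}+O(p^{-1/2})\bigr).
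\]
Together with \eqref{vanish}, this forces $\lambda_1(\fp)-\lambda_2(\fp)\ll p^{-1/2}$ for all these primes.

On the other hand, Rankin--Selberg theory gives
\[
\sum_\fp|\lambda_1(\fp)-\lambda_2(\fp)|^2\frac{\log\Nm\fp}{\Nm\fp^{1+\sigma}}=\frac2\sigma+O(1)\qquad(0<\sigma\leq1).
\]
Take $\sigma=(\log q)^{-1/2}$. The primes just considered contribute $O(1)$. Those of norm greater than $q^{\delta/2}$ contribute $O(q^{-\delta\sigma/4}/\sigma)=o(1)$, by the same formula with $\sigma/2$ in place of $\sigma$. The $O(\log q)$ prime divisors of $\fq\fc_1\fc_2$ contribute $O((\log q)^{1/4})$, since $2\theta<1/4$. The total is $o(1/\sigma)$, which is a contradiction for large $q$. \qed

\end{document}
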